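\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{geometry,mathtools,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\renewcommand\labelenumi{(\roman{enumi})}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\res}{res}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\OO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\KK}{\mathbf K}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ep}{\varepsilon}

\title{The asymptotic in Waring's problem over function fields without a large constant field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the Hardy--Littlewood formula for sums of $n$ $d$th powers in $\F_q[T]$ holds, with a power saving, for all $n>2d$ and over every finite field of characteristic greater than $d$. No further condition on $q$ is needed, and the range of $n$ cannot be enlarged in general. For almost all target polynomials, $d+1$ variables suffice.

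Both results follow from an essentially optimal bound for the $2d$th moment of the Weyl sum, the analogue of Hooley's Hypothesis $K^*$. To prove it, we count polynomial solutions by the dimensions of their tangent spaces, and use Hasse derivatives of high order to remove the exponential loss in B\'ezout's inequality.
\end{abstract}
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For sums of $d$th powers of integers, the asymptotic formula of Hardy and Littlewood is known in about $d^2$ variables \cite{Bourgain,BDG,Wooley}. Recent linear bounds \cite{Davidson} concern the existence of representations. The formula would hold in $2d+1$ variables under Hooley's Hypothesis $K^*$ \cite{Hooley}, which predicts $O(B^{d+\ep})$ solutions of $a_1^d+\cdots+a_d^d=b_1^d+\cdots+b_d^d$ in positive integers up to $B$.

Let $p$ be the characteristic of $\F_q$. Waring's problem in $\F_q[T]$ was treated by the circle method in \cite{Kubota,LiuWooley}. For $p>d$ and arbitrary $q$, Yamagishi \cite{Yamagishi} proved the asymptotic in quadratically many variables. Glas and Hochfilzer \cite{GH} proved it for seven cubes, together with the cubic case of Hypothesis $K^*$. Linear bounds for general $d$ have required a large constant field. Sawin \cite{Sawin}, following Pugin \cite{Pugin}, needed about $4d$ variables. Hase-Liu \cite{HL} reached $n>2d$ under the hypotheses
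\begin{equation}\label{eq:old}
p>(d-1)^2\quad\text{and}\quad q>(d-1)^{\frac{2n}{n-2d}}\Bigl(\frac{12}5d\cdot100^d\Bigr)^{\frac4{n-2d}}.
\end{equation}
For $n=2d+1$ the second condition forces $q>d^{4d}$. We remove that condition and weaken the first to $p>d$.

Let $P_j$ be the space of polynomials in $\F_q[T]$ of degree at most $j$. For $f\in P_{de}$, put
\[N_{e,n}(f)=\#\{(a_1,\ldots,a_n)\in P_e^n: a_1^d+\cdots+a_n^d=f\}.\]
At a closed point $v\in\PP^1$ with residue field of size $Q$, the local density is
\begin{equation}\label{eq:local}
\ell_v(f)=\lim_{r\to\infty}Q^{-r(n-1)}\#\{b\in(\OO_v/\mathfrak m_v^r)^n:b_1^d+\cdots+b_n^d=f\},
\end{equation}
where $f$ is replaced by $T^{-de}f$ if $v=\infty$. Write $\fS(f)=\prod_v\ell_v(f)$. Our main result is the following.

\begin{thm}\label{thm:main}
Let $p>d\ge3$ and $n>2d$, and let $0<\theta<(n-2d)2^{1-d}$. For all $e\ge1$ and $f\in P_{de}$,
\begin{equation}\label{eq:main}
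N_{e,n}(f)=q^{e(n-d)+n-1}\left(\fS(f)+O_{q,d,n,\theta}(q^{-\theta e})\right),
\end{equation}
and $\fS(f)$ lies between two positive constants depending only on $q,d,n$.
\end{thm}

By \cite[Proposition 2]{HL}, the formula is false for $n=2d$ and $f=0$ whenever $-1$ is a $d$th power in $\F_q$, for instance whenever $d$ is odd. So the range of $n$ is optimal. We deduce the theorem from Hypothesis $K^*$ for $\F_q[T]$.

\begin{thm}\label{thm:mean}
Let $p>d\ge3$. The number $M(e)$ of solutions of
\[a_1^d+\cdots+a_d^d=b_1^d+\cdots+b_d^d\qquad(a_i,b_i\in P_e)\]
is $O_{q,d,\ep}(q^{de+\ep e})$ for every $\ep>0$.
\end{thm}

The solutions with $a_i=b_i$ show that the exponent $de$ cannot be lowered. Both theorems are new for $d\ge4$. On average over $f$, we reach the whole range of variables conjectured by Hardy and Littlewood.

\begin{cor}\label{cor:almost}
Let $p>d\ge3$ and $n>d$. There is $\theta>0$ such that \eqref{eq:main} holds for all but $O(q^{de-\theta e})$ of the $f\in P_{de}$. Moreover $\fS(f)\gg_\ep q^{-\ep e}$ for $f\ne0$.
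\end{cor}

Some condition on $p$ is necessary, since all sums of $d$th powers are $p$th powers when $p\mid d$. We do not settle the remaining case, $p<d$ with $p\nmid d$. The essential use of $p>d$ is in Lemma \ref{lem:fractions}.

In \cite{Sawin,HL}, Betti numbers and degrees contribute factors exponential in $e$, and $q$ must be large enough to absorb them. We use the following count instead. A \emph{system of type $(\kappa,e)$} is a tuple $G$ of at most $\kappa$ polynomials in $s\le\kappa$ variables, of total degree at most $\kappa$, with coefficients in $P_{\kappa e}$. We write $G'$ for its Jacobian matrix.

\begin{prop}\label{prop:count}
Let $q$ be any prime power. Let $G$ be a system of type $(\kappa,e)$ with $e\ge1$, and let $B=P_{e_1}\times\cdots\times P_{e_s}$ with $0\le e_i\le e$. For $m\ge0$, the number of $a\in B$ such that
\[G(a)=0\quad\text{and}\quad\dim_{\F_q}\{x\in B:G'(a)x=0\}\le m\]
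is $O_{q,\kappa,\ep}(q^{m+\ep e})$.
\end{prop}

B\'ezout's inequality would give $C^eq^m$ here; see \cite{BBCL} for a recent use of such tangent space counts. We apply the proposition twice. The first application bounds $M(e)$ by a $d$th moment of the number of points on the singular loci of \cite{Sawin,HL}. The second bounds that moment, by a version of Sawin's logarithmic derivative calculation \cite[Lemma 4.7]{Sawin}. As in \cite{HL}, the singular loci are counted collectively.

The proposition reduces to the case of rigid solutions, which have no tangent vectors even in slightly larger degree. Give the $j$th Hasse derivative of a solution the weight $2j-1$. Rigidity implies that, in a suitable frame, each derivative equals an expression of lower weight plus an error that is small at infinity. A typical monomial of weight about $N^2$ has on the order of $N\log N$ factors, whereas lowering the weight by $h$ divides the number of monomials by about $\exp(h/N)$. Taking $h$ between $N$ and $N\log N$, we find combinations of monomials whose values are too small to be non-zero. These differential equations eventually leave room for only $q^{\ep e}$ solutions.

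This use of the factor $\log N$ comes from the theory of jet differentials of Green--Griffiths \cite{GG} and Demailly \cite{Demailly}. The weight-lowering step is modelled on the hidden-derivative interpolation of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ} for Reed--Solomon codes over large prime fields; see also \cite{Jeronimo}. For earlier uses of jets to study rational points in characteristic $p$, see \cite{BV,GR}. When $p$ is fixed, a single differential equation says little about the number of solutions. We therefore prove an inequality for the Hilbert function of the jets, with a constant that is uniform over all subsets of the rigid solutions.

Section \ref{sec:circle} contains the standard circle method estimates. Section \ref{sec:singular} derives Theorem \ref{thm:mean} from Proposition \ref{prop:count}. Section \ref{sec:jets} proves the inequality for jets, and Section \ref{sec:rigid} uses it to count rigid solutions. The remaining proofs are in Section \ref{sec:end}.

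\section{The circle method estimates}\label{sec:circle}

In this section and the next, $p>d\ge3$ and $n>d$. Implied constants may depend on $q,d,n,\ep$, and $\ep$ may change from line to line.

Let $\psi$ be a non-trivial additive character of $\F_q$, and let $S(\alpha)=\sum_{a\in P_e}\psi(\alpha(a^d))$ for $\alpha\in P_{de}^\vee$. If $\E_\alpha$ denotes the average over $P_{de}^\vee$, then
\[N_{e,n}(f)=\E_\alpha\,\psi(-\alpha(f))S(\alpha)^n\quad\text{and}\quad M(e)=\E_\alpha|S(\alpha)|^{2d}.\]
We keep the dissection of \cite{Sawin,HL}. Viewing $P_j$ as $H^0(\PP^1,\OO(j\infty))$, we call $\alpha$ a \emph{major arc} if it factors through restriction to a finite subscheme $Z\subset\PP^1$ of degree at most $e+1$, and a \emph{minor arc} otherwise.

\subsection{The major arcs}

A functional $\beta$ on $H^0(Z,\OO(de\infty))$ is \emph{primitive} if it factors through no proper subscheme. Put
\[S_Z(\beta)=q^{-\deg Z}\sum_{b\in H^0(Z,\OO(e\infty))}\psi(\beta(b^d)),\qquad
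A_Z(f)=\sum_{\beta\text{ primitive}}S_Z(\beta)^n\psi(-\beta(f|_Z)).\]
The following facts are standard and hold for every $q$; see \cite[Section 3]{Sawin}.
\begin{enumerate}
\item The major arcs contribute $q^{e(n-d)+n-1}\sum_{\deg Z\le e+1}A_Z(f)$ to $N_{e,n}(f)$.
\item The function $Z\mapsto A_Z(f)$ is multiplicative over disjoint unions, and $\sum_{m=0}^rA_{m[v]}(f)$ is the $r$th term of the sequence in \eqref{eq:local}.
\item Let $\beta$ be primitive on $m[v]$, where $m=kd+j$ with $1\le j\le d$. Then $|S_{m[v]}(\beta)|$ is at most $(d-1)Q^{-k-1/2}$ if $j=1$, and at most $Q^{-k-1}$ otherwise.
\end{enumerate}

\begin{lem}\label{lem:major}
Let $\mathfrak T(f)=\fS(f)-\sum_{\deg Z\le e+1}A_Z(f)$. If $n>2d$, then $\fS(f)\asymp1$ and $\mathfrak T(f)\ll q^{-(n-2d)e/d}$. If $n>d$ and $f\ne0$, then $\fS(f)\gg q^{-\ep e}$ and $\mathfrak T(f)\ll q^{-e/(2d)+\ep e}$.
\end{lem}
\begin{proof}
We first show that $\ell_v(f)\ge Q^{1-n}$. In $\F_Q$, the non-zero sums of $j$ $d$th powers form a union of cosets of $(\F_Q^\times)^d$. This union grows with $j$ until it stabilizes, so the sums of $d$ $d$th powers form an additive group. The group is all of $\F_Q$, since the $(d-1)$st difference of $x^d$ is $d!\,x$ plus a constant. Hence there is a solution modulo $v$ with $b_n=1$, and Hensel's lemma gives the claim.

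For fixed $0\le\delta<n/d-1$, fact (iii) gives
\begin{equation}\label{eq:euler}
\sum_{m\ge1}Q^{\delta m}|A_{m[v]}(f)|\ll Q^{1+\delta-n/2}+Q^{d(1+\delta)-n}.
\end{equation}
If $n>2d$, take $\delta=n/d-2$. The right side is then $O(Q^{-2})$. Thus $\sum_Zq^{\delta\deg Z}|A_Z(f)|\ll1$ and $\ell_v(f)=1+O(Q^{-2})$, which gives both assertions.

If $n>d$ and $f\ne0$, take $\delta=1/(2d)$, so that \eqref{eq:euler} is $O(Q^{-1/2})$. The section $f$ vanishes at $o(e)$ closed points. At any other point, $A_{m[v]}(f)=0$ for $m\ge2$ by Hensel's lemma, and $A_{[v]}(f)\ll Q^{(1-n)/2}$ by the classical count for diagonal equations. There the left side of \eqref{eq:euler} is $O(Q^{-4/3})$. We conclude as before, losing a factor $\exp(o(e))$.
\end{proof}

\subsection{The minor arcs}

Weyl's inequality is enough for our purposes.

\begin{lem}\label{lem:weyl}
Every minor arc satisfies $S(\alpha)\ll q^{e-2^{1-d}e+\ep e}$.
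\end{lem}
\begin{proof}
After $d-1$ Weyl differencings, $|q^{-e-1}S(\alpha)|^{2^{d-1}}$ is at most the proportion of $(x_1,\ldots,x_{d-1})\in P_e^{d-1}$ whose product $y$ satisfies $\alpha(yP_e)=0$. No non-zero $x\in P_e$ satisfies $\alpha(xP_{(d-1)e})=0$, since otherwise $\alpha$ would factor through the divisor of the section $x$. So the admissible $y$ form a subspace of $P_{(d-1)e}$ of dimension $(d-2)e$. By the divisor bound, the non-zero ones come from $O(q^{(d-2)e+\ep e})$ tuples, and $y=0$ comes from $O(q^{(d-2)e})$ tuples. The proportion is therefore $O(q^{-e+\ep e})$.
\end{proof}

\section{Counting points on the singular loci}\label{sec:singular}

In this section we assume Proposition \ref{prop:count} and prove Theorem \ref{thm:mean}. Let $P_e^*$ be the set of squarefree polynomials of degree exactly $e$, and let
\[\Sing^*_\alpha=\{a\in P_e^*:\alpha(a^{d-1}P_e)=0\}.\]
These are singular points of the form $a\mapsto\alpha(a^d)$. We need the following moment estimate.

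\begin{prop}\label{prop:moment}
We have $\sum_{\alpha\in P_{de}^\vee}(\#\Sing^*_\alpha)^d\ll q^{de+\ep e}$.
\end{prop}

\subsection{Fractions representing a functional}

Let $\res$ denote the coefficient of $T^{-1}$ in the expansion at infinity. A rational function $\omega$ of negative degree \emph{represents} the functional $F\mapsto\res(F\omega)$ on $P_{de}$. Two such functions represent the same functional exactly when their difference has degree at most $-de-2$.

Let $\mathbf h=(h_1,\ldots,h_{d-1})$ be a tuple of non-negative integers with sum $h\le e$. A \emph{fraction of shape $\mathbf h$} is a fraction $w/Z$ in lowest terms, of negative degree, with
\[Z=z_1z_2^2\cdots z_{d-1}^{d-1},\]
where $z_j$ is monic of degree $h_j$ and $z=z_1\cdots z_{d-1}$ is squarefree. Let $\nu_{\mathbf h}(\alpha)$ be the number of such fractions representing $\alpha$. Since $\deg Z\le(d-1)h$,
\begin{equation}\label{eq:fractions}
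\sum_\alpha\nu_{\mathbf h}(\alpha)\le q^{dh}.
\end{equation}

\begin{lem}\label{lem:fractions}
Uniformly in $\alpha$ and $\mathbf h$, we have $\nu_{\mathbf h}(\alpha)\ll q^{\ep e}$.
\end{lem}
\begin{proof}
Fix one fraction $w_0/Z_0$ of shape $\mathbf h$ representing $\alpha$, and put $m=\deg Z_0$. Every other one satisfies
\begin{equation}\label{eq:close}
wZ_0-w_0\prod_jz_j^j=c\quad\text{with }\deg c\le2m-de-2.
\end{equation}
If $2m<de+2$, the fraction is unique. Otherwise, regard \eqref{eq:close} as a system of type $(d^2,de)$ in the unknowns $z_j\in P_{h_j}$, $w\in P_m$ and $c\in P_{2m-de-2}$. By Proposition \ref{prop:count}, it suffices to show that the tangent space at a fraction of shape $\mathbf h$ has dimension at most $d-1$.

Let $(\dot z_j,\dot w,\dot c)$ be a tangent vector, and put $\dot Z=Z\sum_jj\dot z_j/z_j$. Then $\dot c=\dot wZ_0-w_0\dot Z$, so
\[Z_0(\dot wZ-w\dot Z)=\dot cZ-c\dot Z.\]
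Hence $\dot wZ-w\dot Z$ has degree at most $2m-de-2$. It is also divisible by $Z/z$, which has degree $m-h$. As $m+h\le dh\le de$, it must vanish.

Since $w$ is coprime to $Z$, it follows that $Z\mid\dot Z$. Thus $\sum_jj\dot z_j/z_j$ is a polynomial. The $z_j$ are pairwise coprime and $j<p$, so each $\dot z_j$ is a scalar multiple of $z_j$. These $d-1$ scalars determine $\dot w$ and $\dot c$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:moment}]
Let $a\in P_e^*$. The $q^{(d-1)e}$ fractions of negative degree with denominator $a^{d-1}$ represent distinct functionals vanishing on $a^{d-1}P_e$. By counting, they represent all of them. Because $a$ is squarefree, each of these fractions, in lowest terms, has some shape $\mathbf h$ with $z\mid a$. Therefore
\[\#\Sing^*_\alpha\le\sum_{\mathbf h}\nu_{\mathbf h}(\alpha)q^{e+1-h}.\]
There are $O(e^{d-1})$ shapes. By H\"older's inequality, Lemma \ref{lem:fractions} and \eqref{eq:fractions},
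\[\sum_\alpha(\#\Sing^*_\alpha)^d\ll q^{\ep e}\sum_{\mathbf h}q^{d(e-h)}\sum_\alpha\nu_{\mathbf h}(\alpha)\ll q^{de+\ep e}.\qedhere\]
\end{proof}

\subsection{The mean value}

\begin{proof}[Proof of Theorem \ref{thm:mean}]
Let $M^*(e)$ count the solutions with all variables in $P_e^*$. For $a\in(P_e^*)^d$, let $t(a)$ be the dimension of the kernel of
\begin{equation}\label{eq:differential}
P_e^d\to P_{de},\qquad x\mapsto a_1^{d-1}x_1+\cdots+a_d^{d-1}x_d.
\end{equation}
Let $r_t(f)$ be the number of $a\in(P_e^*)^d$ with $\sum a_i^d=f$ and $t(a)=t$. Proposition \ref{prop:count} gives $r_t(f)\ll q^{t+\ep e}$. As $t$ takes $O(e)$ values,
\[M^*(e)=\sum_f\Bigl(\sum_tr_t(f)\Bigr)^2\ll e\sum_{f,t}r_t(f)^2\ll q^{\ep e}\sum_{a\in(P_e^*)^d}q^{t(a)}.\]
The cokernel of \eqref{eq:differential} has dimension $t(a)-d+1$. Its dual consists of the $\alpha$ for which $a_1,\ldots,a_d\in\Sing^*_\alpha$. Hence
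\[\sum_aq^{t(a)}=q^{d-1}\sum_\alpha(\#\Sing^*_\alpha)^d,\]
and Proposition \ref{prop:moment} gives $M^*(e)\ll q^{de+\ep e}$.

Every non-zero element of $P_e$ is uniquely $b^2c$ with $b$ monic and $c\in P_j^*$ for some $j\le e$. Given $j$, there are $O(q^{(e-j)/2})$ choices of $b$. The part of $S(\alpha)$ with given $j$ and $b$ has $2d$th moment $M^*(j)$. Minkowski's inequality now gives
\[M(e)^{1/2d}\ll1+\sum_{j=0}^eq^{(e-j)/2}M^*(j)^{1/2d}\ll q^{e/2+\ep e}.\qedhere\]
\end{proof}

\section{Jets of rigid solutions}\label{sec:jets}

We turn to Proposition \ref{prop:count}, so the characteristic is now arbitrary. Extend $\deg$ to $K=\F_q(T)$, and to vectors and matrices by taking the maximum over entries. The \emph{height} of an element of $K$ is the larger of the degrees of its numerator and denominator.

Fix $0<\sigma\le1$, and let $G$ be a system of type $(\kappa,e)$. A solution $a\in P_e^s$ is \emph{$\sigma$-rigid} if every non-zero $x\in\F_q[T]^s$ with $G'(a)x=0$ has degree greater than $(1+\sigma)e$.

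The Hasse derivatives on $K$ are defined by $x(T+z)=\sum_j(\partial_jx)z^j$. Let $Y_j$ be the vector-valued function $a\mapsto\partial_ja$. Fix positive integers $N$ and $L$. A \emph{$Y$-monomial} is a product of one coordinate from each of $Y_{j_1},\ldots,Y_{j_m}$, where $m\ge0$, $1\le j_i<N$, and repetitions are allowed. Its \emph{weight} and \emph{excess} are
\[\sum_i(2j_i-1)\quad\text{and}\quad\sum_i(2j_i-1-L)_+,\]
where $x_+=\max(x,0)$. The excess has two useful properties. First, the weight exceeds the excess by at most $Lm$. Second, replacing a factor by a monomial of no greater weight does not increase the excess.

For $\Sigma\subset K^s$, let $R_\Sigma(W,X)$ be the dimension of the $K$-space of functions on $\Sigma$ spanned by the $Y$-monomials of weight at most $W$ and excess at most $X$. This section proves the following inequality.

\begin{prop}\label{prop:growth}
There is $C=C(\kappa,\sigma)\ge2$ with the following property. For every set $\Sigma$ of $\sigma$-rigid solutions of a system of type $(\kappa,e)$, all $N,L$, and all real $X\ge0$ and $t\ge CL$,
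\[R_\Sigma(X+2t,X)\le C^L(X+2t)^C\,R_\Sigma(X+t,X).\]
\end{prop}

Implied constants in this section depend only on $\kappa$.

\subsection{A frame for the kernel}

\begin{lem}\label{lem:frame}
Let $a$ be $\sigma$-rigid and put $J=G'(a)$. There are $s\times s$ matrices $\tau,g$ over $\F_q[T]$ and matrices $\Gamma,\Gamma'$ over $K$, all with entries of height $O(e)$, such that every $y\in K^s$ satisfies
\[y=\tau gy+\Gamma Jy\quad\text{and}\quad\deg(gy-\Gamma'Jy)\le\deg y-(1+\sigma)e.\]
\end{lem}
\begin{proof}
Choose a basis $\tau_1,\ldots,\tau_\rho$ of the module $\ker J\cap\F_q[T]^s$ with $\sum\deg\tau_i$ minimal, and let $\tau$ have these columns. Their vectors of leading coefficients are linearly independent, since a dependence would let us shorten one column. Hence $\deg\sum c_i\tau_i=\max(\deg c_i+\deg\tau_i)$. By Cramer's rule, $\ker J$ is spanned over $K$ by polynomial vectors of degree $O(e)$. Each $\tau_i$ occurs in the expansion of one of them, so $\deg\tau_i=O(e)$.

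The module is a direct summand of $\F_q[T]^s$, so the maximal minors of $\tau$ generate the unit ideal. Combining adjugates with a B\'ezout identity gives a polynomial matrix $g$ of degree $O(e)$ with $g\tau=1$.

By the independence of the leading coefficients, some $\rho$ rows of $\tau$ form a matrix $\tau_0\operatorname{diag}(T^{\deg\tau_i})$ with $\tau_0$ invertible over the local ring at infinity. Inverting it gives a second left inverse $g_\infty$ of $\tau$, with entries of height $O(e)$. Rigidity gives $\deg g_\infty\le-(1+\sigma)e$.

The matrix $1-\tau g$ kills $\ker J$. By Cramer's rule it equals $\Gamma J$ for some $\Gamma$ with entries of height $O(e)$. This is the first identity. Applying $g_\infty$ to it gives $g_\infty y=gy+g_\infty\Gamma Jy$, so we take $\Gamma'=-g_\infty\Gamma$. Finally, pad $\tau$ with zero columns, and $g$ and $\Gamma'$ with zero rows. If $\rho=0$, these three matrices are zero.
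\end{proof}

Choose such matrices for each $a\in\Sigma$, and regard them as functions on $\Sigma$. They need not depend algebraically on $a$, and we never differentiate them. Put
\[\Theta_j=gY_j,\qquad V_j=\Gamma'JY_j,\qquad U_j=\Theta_j-V_j.\]
Since $Y_j$ takes values in $P_e^s$, at every point of $\Sigma$ we have
\begin{equation}\label{eq:sizes}
\Theta_j\in\F_q[T]^s,\qquad\deg U_j\le-\sigma e,\qquad\deg V_j\le O(e),
\end{equation}
uniformly in $j$. We define $\Theta$-monomials, and their weight and excess, as for $Y$.

\subsection{Lowering the weight}

Let $b_1,\ldots,b_r\colon\Sigma\to K$ be the coordinates of $a$ and the entries of $\tau,g,\Gamma,\Gamma'$, so that $r=O(1)$. For a positive integer $D$, let $\CC_D$ be the $\F_q$-span of the functions
\[T^ib_1^{\beta_1}\cdots b_r^{\beta_r}\qquad(0\le i\le De,\ 0\le\beta_1,\ldots,\beta_r\le D).\]
Then $\CC_D\CC_{D'}\subset\CC_{D+D'}$. At any one point of $\Sigma$, the elements of $\CC_D$ have degree at most $O(De)$ and a common denominator of degree $O(De)$.

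\begin{lem}\label{lem:expand}
Let $C_0=2\kappa+1$ and $1\le j<N$. Each coordinate of $Y_j$ or $V_j$ is a sum of terms $c\mu$, where $\mu$ is a $\Theta$-monomial of some weight $2j-1-\nu$. For $Y_j$ we have $\nu\ge0$ and $c\in\CC_{C_0\nu+1}$. For $V_j$ we have $\nu\ge1$ and $c\in\CC_{C_0\nu}$.
\end{lem}
\begin{proof}
Substitute $T+z$ for $T$ in the identity $G(a)=0$, and take the coefficient of $z^j$. It is a sum of $Y$-monomials with $m\le\kappa$ factors and $j_1+\cdots+j_m\le j$, with coefficients in $\CC_\kappa$. The terms with $m=1$ and $j_1=j$ add up to $JY_j$. Every other term has weight at most $2j-2$.

Expand these other terms by induction on $j$. This writes each coordinate of $JY_j$ as a sum of terms $c\mu$ of weight $2j-1-\nu$, with $\nu\ge1$ and $c\in\CC_{2\kappa+C_0(\nu-1)}$. The lemma now follows from $V_j=\Gamma'JY_j$ and $Y_j=\tau\Theta_j+\Gamma JY_j$.
\end{proof}

Fix $X$. Let $F(W,D)$ be the $\F_q$-space of functions on $\Sigma$ spanned by the products $c\mu$, where $c\in\CC_D$ and $\mu$ is a $\Theta$-monomial of weight at most $W$ and excess at most $X$. For a positive integer $l$, the space $\CC_{lD}$ is a sum of $l^{r+1}$ monomial multiples of $\CC_D$. Hence
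\begin{equation}\label{eq:doubling}
\dim F(W,lD)\le l^{r+1}\dim F(W,D).
\end{equation}

Let $C_1$ be a large integer, to be chosen in terms of $\kappa$ and $\sigma$. Suppose $t\ge C_1L$, and put
\[W=X+2t,\qquad h=\Bigl\lfloor\frac t{C_1L}\Bigr\rfloor,\qquad D=\lceil3C_0W\rceil,\qquad u_0=2C_1L.\]
Note that $t\le u_0h\le2t$. Write $F_u=F(X+t+uh,h)$ and $F_*=F(X+t,D)$.

\begin{lem}\label{lem:lower}
If $C_1$ is large enough, then for $1\le u\le u_0$,
\[\dim F_u\le\dim F_*+\sum_{l=1}^{u-1}(3C_0l)^{r+1}\dim F_{u-l}.\]
\end{lem}
\begin{proof}
By \eqref{eq:doubling}, it suffices to construct an injective linear map
\[\Psi\colon F_u\to F_*+\sum_{l=1}^{u-1}F\bigl(X+t+(u-l)h,\,3C_0lh\bigr).\]
Choose a basis of $F_u$ consisting of products $c\mu$ as above. If $\mu$ has weight at most $X+t$, let $\Psi(c\mu)=c\mu\in F_*$. Otherwise, as its excess is at most $X$, the monomial $\mu$ has $m>t/L\ge C_1h$ factors. Write them as $\Theta^{(i)}=U^{(i)}+V^{(i)}$ for $1\le i\le m$, and let
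\[\Psi(c\mu)=c\sum_{\substack{I\subset\{1,\ldots,m\}\\|I|\ge h}}\ \prod_{i\in I}V^{(i)}\prod_{i\notin I}U^{(i)}.\]

We check that this lies in the stated space. Substitute $U^{(i)}=\Theta^{(i)}-V^{(i)}$. Every resulting product still has at least $h$ factors $V^{(i)}$. Expanding them by Lemma \ref{lem:expand} gives terms of excess at most $X$, whose weight is less than that of $\mu$ by some $\nu\ge h$, and whose coefficient lies in $\CC_{h+C_0\nu}$. Let $l=\lfloor\nu/h\rfloor$. If $l<u$, the term lies in the $l$th summand, since $h+C_0\nu\le3C_0lh$. If $l\ge u$, it lies in $F_*$, since $\nu\le X+3t$ gives $h+C_0\nu\le D$.

Now suppose that $\Psi(\Phi)=0$. Then $\Phi=\Phi-\Psi(\Phi)$ is an $\F_q$-combination of the omitted products, those with $|I|<h$. By \eqref{eq:sizes}, for every $a\in\Sigma$,
\[\deg\Phi(a)\le O(he)-(C_1-1)\sigma he.\]
On the other hand, $\Theta$-monomials take polynomial values. So $\Phi(a)$ has a denominator of degree $O(he)$, and it is either zero or of degree at least $-O(he)$. Neither implied constant depends on $C_1$. For large $C_1$ we conclude that $\Phi=0$.
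\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:growth}]
Choose $C_2=O(1)$ with $C_2^{-1}+\sum_{l\ge1}(3C_0l)^{r+1}C_2^{-l}\le1$. By Lemma \ref{lem:lower} and induction, $\dim F_u\le C_2^u\dim F_*$ for $1\le u\le u_0$.

Take $R_\Sigma(W,X)$ $Y$-monomials of weight at most $W$ and excess at most $X$ that are independent over $K$. Their products with $1,T,\ldots,T^{e-1}$ are independent over $\F_q$. By Lemma \ref{lem:expand} these products lie in $F(W,D)$, since $C_0W+W+1\le D$. Thus
\[eR_\Sigma(W,X)\le\dim F(W,D)\le D^{r+1}\dim F_{u_0}\le D^{r+1}C_2^{u_0}\dim F_*.\]

Let $\mathcal Y$ be the $\F_q$-span of the products $T^i\mu$, where $0\le i\le De$ and $\mu$ is a $Y$-monomial of weight at most $X+t$ and excess at most $X$. Substituting $\Theta_j=gY_j$ shows that $F_*$ is contained in the sum of the spaces $b_1^{\beta_1}\cdots b_r^{\beta_r}\mathcal Y$ with $0\le\beta_i\le2D$. The functions in $\mathcal Y$ take values in $P_{2De}$. They are determined by their values at $R_\Sigma(X+t,X)$ suitable points, because their $K$-span has that dimension. Hence
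\[\dim F_*\le(2D+1)^{r+1}eR_\Sigma(X+t,X).\]
The factors $e$ cancel, and we obtain
\[R_\Sigma(W,X)\le C_2^{2C_1L}(2D+1)^{2r+2}R_\Sigma(X+t,X).\]
As $D=O(W)$, this proves the proposition.
\end{proof}

\section{Counting rigid solutions}\label{sec:rigid}

We now prove the rigid case of Proposition \ref{prop:count}.

\begin{prop}\label{prop:rigid}
A system of type $(\kappa,e)$ has $O_{q,\kappa,\sigma,\ep}(q^{\ep e})$ solutions that are $\sigma$-rigid.
\end{prop}

The plan is as follows. A polynomial of degree $e$ splits into $k$ polynomials of degree at most $e/k$. If the solutions lie on a variety of dimension $u$ in these coordinates, there are $O(q^{ue/k})$ of them. We choose $u/k$ almost as small as possible. This determines $R_\Sigma$ accurately enough to contradict Proposition \ref{prop:growth}, unless $u/k$ is small.

\subsection{Splitting the coordinates}

Let $k$ be a power of $p$, and let $\phi_k\colon K\to K$ be the field embedding $x(T)\mapsto x(T^k)$. Every $x\in K$ is uniquely $\sum_{0\le l<k}T^l\phi_k(x_l)$. Applying this to each coordinate gives a bijection $\Lambda_k\colon K^s\to K^{sk}$, which maps $P_e^s$ into $P_{\lfloor e/k\rfloor}^{sk}$. From $(T+z)^k=T^k+z^k$ we get
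\begin{equation}\label{eq:blocks}
\partial_{kj+m}x=\sum_{l=m}^{k-1}\binom lmT^{l-m}\phi_k(\partial_jx_l)\qquad(0\le m<k).
\end{equation}
This system is unitriangular. So the coordinates of $Y_{kj},\ldots,Y_{kj+k-1}$ span the same $K$-space of functions as those of $\phi_k\circ\partial_j\circ\Lambda_k$.

\subsection{Passing to a limit}

Suppose that Proposition \ref{prop:rigid} is false. Then there are $\gamma>0$ and, for infinitely many $e$, a system of type $(\kappa,e)$ whose set $\Sigma_e$ of $\sigma$-rigid solutions has at least $q^{\gamma e}$ elements. We may assume that $s$ is constant. Fix a non-principal ultrafilter on these $e$; limits in $e$ and the phrase ``almost all $e$'' refer to it. Let $\KK$ be the ultrapower of $K$. The maps $\partial_j,\phi_k,\Lambda_k$ extend to $\KK$ termwise.

Call $\Omega\subset\KK^s$ \emph{large} if it is the ultraproduct of subsets $\Omega_e\subset\Sigma_e$ with $\lim|\Omega_e|/|\Sigma_e|>0$. Define $R_\Omega(W,X)$ as before, over $\KK$. It is the largest size of a non-zero minor in a matrix of values of finitely many monomials. It therefore equals $R_{\Omega_e}(W,X)$ for almost all $e$, and Proposition \ref{prop:growth} holds for $\Omega$ with the same constant $C$.

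Consider a finite list of termwise defined functions on a large set $\Omega$. For any polynomial over $\KK$ in these functions, either its zero set in $\Omega$ or the complement is large. Choose a large $\Omega'\subset\Omega$ on which the ideal of polynomial relations among the functions is maximal; this is possible by the Hilbert basis theorem. A polynomial that vanishes on a large subset of $\Omega'$ then vanishes on all of $\Omega'$. In particular, the functions generate an integral domain on $\Omega'$. We say that $\Omega'$ is \emph{generic} for them.

Let $\dim_k\Omega$ be the Krull dimension of the $\KK$-algebra of functions on $\Omega$ generated by the coordinates of $\Lambda_k$.

\begin{lem}\label{lem:chart}
Let $\Omega$ be large and let $k$ be a power of $p$. There are a large $\Omega'\subset\Omega$, an integer $u$ with $\gamma k\le u\le\dim_k\Omega$, an ordering $(x_1,\ldots,x_u,y_1,\ldots,y_{sk-u})$ of the coordinates of $\Lambda_k$, and polynomials $H_1,\ldots,H_{sk-u}$ over $\KK$, such that everywhere on $\Omega'$,
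\[H_i(x,y)=0\quad\text{and}\quad\Delta:=\det(\partial H_i/\partial y_l)\ne0.\]
\end{lem}
\begin{proof}
Pass to a subset that is generic for $\Lambda_k$, and let $u\le\dim_k\Omega$ be the dimension of the resulting domain. An algebra of $\KK$-valued functions stays reduced after every finite extension of $\KK$. So this domain is geometrically reduced, and hence generically smooth. The Jacobian criterion gives relations $H_i$ and a minor $\Delta$ that is non-zero in the domain. The zero set of $\Delta$ is not large, and we let $\Omega'$ be its complement.

For almost all $e$, the set $\Omega'_e$ satisfies corresponding conditions over $K$, of degrees independent of $e$. By B\'ezout's theorem, each value of $x$ allows $O(1)$ values of $y$. Thus $q^{\gamma e}\ll|\Omega'_e|\ll q^{ue/k}$, which gives $u\ge\gamma k$.
\end{proof}

We now choose the parameters, in the following order. First choose $0<\lambda<1$ and $\eta>0$ with
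\begin{equation}\label{eq:parameters}
\gamma\log(1/\lambda)\ge16(\log C+2)\quad\text{and}\quad\eta/2+2\sqrt{s\eta}\le\lambda.
\end{equation}
Let $\delta$ be the infimum of $(\dim_k\Omega)/k$ over all large $\Omega$ and all powers $k$ of $p$. Choose $k$ and $\Omega$ with $\dim_k\Omega\le(\delta+\eta)k$, and fix the data of Lemma \ref{lem:chart}. Then
\[\gamma k\le u\le(\delta+\eta)k.\]
Finally, let $N$ be a large power of $p$, and put $L=\lceil\lambda N\rceil$. For the rest of this section, asymptotic notation refers to $N\to\infty$ with the earlier choices fixed.

Let $\Omega''\subset\Omega'$ be generic for $Y_0,\ldots,Y_{N-1}$, and write $R=R_{\Omega''}$. Put
\[\xi_{j,i}=\phi_k(\partial_jx_i)\quad\text{and}\quad\omega_{j,i}=2k(j+1)\qquad(0\le j<N/k,\ 1\le i\le u).\]
Let $\mathcal I$ be the set of these indices $(j,i)$ with $j\ge1$. For $\mathcal J\subset\mathcal I$, put
\[\Pi(\mathcal J)=\prod_{\iota\in\mathcal J}\bigl(1-\exp(-\omega_\iota/N)\bigr)^{-1}.\]

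\subsection{The upper bound}

\begin{lem}\label{lem:upper}
For $1\le W\le N^3$ and every $X\ge0$,
\[\log R(W,X)\le W/N+\log\Pi(\mathcal I)+O(\log N).\]
\end{lem}
\begin{proof}
Apply $\partial_j$, with $j\ge1$, to the equations $H_i(x,y)=0$. As in Lemma \ref{lem:expand}, the result is linear in $\partial_jx$ and $\partial_jy$ up to terms of weight at most $2j-2$, and we can solve for $\partial_jy$ by dividing by $\Delta$. By induction, each coordinate of $\partial_jy$ is a combination of monomials of weight at most $2j-1$ in the derivatives of $x$. The coefficients are polynomials over $\KK$ of degree $O(j)$ in $x,y,\Delta^{-1}$.

Now apply $\phi_k$ and use \eqref{eq:blocks}. The weight of $Y_{kj+m}$ is at least $k(2j-1)$. So every $Y$-monomial of weight at most $W$ is a combination of the products
\[\prod_{(j,i)\in\mathcal I}\xi_{j,i}^{l_{j,i}}\quad\text{with}\quad\sum k(2j-1)l_{j,i}\le W.\]
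The coefficients are polynomials of degree $O(W)$ in $sk+1$ fixed functions, so they lie in a space of dimension $N^{O(1)}$. The number of products is at most
\[\exp(W/N)\prod_{1\le j<N/k}\bigl(1-\exp(-k(2j-1)/N)\bigr)^{-u}.\]
The factors with $j\le2$ contribute $N^{O(1)}$. The others contribute at most $\Pi(\mathcal I)$, since $k(2j-1)\ge\omega_{j-2,i}$.
\end{proof}

\subsection{The lower bound}

\begin{lem}\label{lem:independent}
There is $\mathcal J\subset\mathcal I$ such that the functions $\xi_\iota$ with $\iota\in\mathcal J$ are algebraically independent over $\KK$ on $\Omega''$, and
\[|\mathcal I\setminus\mathcal J|\le\eta N,\qquad\log\Pi(\mathcal I)-\log\Pi(\mathcal J)\le2\sqrt{s\eta}\,N.\]
\end{lem}
\begin{proof}
Let $\mathcal B$ be the domain generated by $Y_0,\ldots,Y_{N-1}$ on $\Omega''$. By \eqref{eq:blocks} with $N$ in place of $k$, it is also generated by $\phi_N\circ\Lambda_N$. A field embedding preserves the rank of a matrix. So the polynomials of at most a given degree in $\Lambda_N$, and in $\phi_N\circ\Lambda_N$, span spaces of functions of the same dimension. Consequently $\dim\mathcal B=\dim_N\Omega''\ge\delta N$.

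By \eqref{eq:blocks}, the algebra $\mathcal B$ is also generated by the $\xi_{j,i}$ and the $\phi_k(\partial_jy)$ with $0\le j<N/k$. Since $\Delta\ne0$, the coordinates of $\phi_k(y)$ are algebraic over the $\xi_{0,i}$. By the proof of Lemma \ref{lem:upper}, the $\phi_k(\partial_jy)$ are rational in $\phi_k(y)$ and the $\xi_{j,i}$. Hence the $\xi_{j,i}$ contain a transcendence basis of the fraction field of $\mathcal B$. There are $uN/k\le(\delta+\eta)N$ of them, so the basis omits at most $\eta N$. Let $\mathcal J$ index its members with $j\ge1$.

Each value of $j$ occurs $u\le sk$ times, so the $m$th smallest of the omitted $\omega_\iota$ is at least $m/s$. For $x>0$ we have $-\log(1-\exp(-x))\le\log(1+1/x)\le x^{-1/2}$. Therefore
\[\log\Pi(\mathcal I\setminus\mathcal J)\le\sum_{1\le m\le\eta N}\sqrt{sN/m}\le2\sqrt{s\eta}\,N.\qedhere\]
\end{proof}

We count monomials in these independent functions using the usual model for random partitions \cite{Fristedt}.

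\begin{proof}[Proof of Proposition \ref{prop:rigid}]
For $\iota\in\mathcal J$, choose independent random integers $l_\iota\ge0$, with probabilities proportional to $\exp(-\omega_\iota l_\iota/N)$. Put
\[w=\sum_{\iota\in\mathcal J}\omega_\iota l_\iota\quad\text{and}\quad w'=\sum_{\iota\in\mathcal J}(\omega_\iota-L)_+l_\iota.\]
By \eqref{eq:blocks}, the function $\prod\xi_\iota^{l_\iota}$ is a combination of $Y$-monomials of weight at most $w$ and excess at most $w'$. Define
\[W=\E w+N^{5/3},\qquad X=\E w'+N^{5/3},\qquad t=(W-X)/2.\]

The variable $l_\iota$ has mean $(\exp(\omega_\iota/N)-1)^{-1}\le N/\omega_\iota$ and variance at most $(N/\omega_\iota)^2$. Since $|\mathcal J|\le sN$, we have $W=O(N^2)$, and $w,w'$ have variance at most $sN^3$. By Chebyshev's inequality, with probability at least $1/2$ both lie within $N^{5/3}$ of their means. Each single outcome has probability $\exp(-w/N)/\Pi(\mathcal J)$, and distinct outcomes give linearly independent functions. Hence
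\[\log R(W,X)\ge W/N+\log\Pi(\mathcal J)-o(N).\]
Lemmas \ref{lem:upper} and \ref{lem:independent} now give
\begin{equation}\label{eq:ratio}
\log\frac{R(X+2t,X)}{R(X+t,X)}\ge\frac tN-2\sqrt{s\eta}\,N-o(N).
\end{equation}

It remains to estimate
\[2t=\sum_{\iota\in\mathcal J}\frac{\min(\omega_\iota,L)}{\exp(\omega_\iota/N)-1}.\]
Each term is at most $N$, so extending the sum to $\mathcal I$ adds at most $\eta N^2$. Since $\omega_\iota\le2N$, each term with $\omega_\iota\ge L$ is at least $LN/(4\omega_\iota)$. For large $N$ this gives
\[2t\ge\frac{uLN}{8k}\sum_{L/(2k)\le m\le N/k}\frac1m-\eta N^2\ge\Bigl(\frac{\gamma\lambda}8\log\frac1\lambda-\eta\Bigr)N^2.\]
By \eqref{eq:parameters}, the right side of \eqref{eq:ratio} is therefore at least $\lambda N(\log C+1)-o(N)$. Also $t\gg N^2$, so $t\ge CL$ for large $N$. Proposition \ref{prop:growth} then bounds the left side of \eqref{eq:ratio} by $\lambda N\log C+O(\log N)$. This is a contradiction.
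\end{proof}

\section{Completing the proofs}\label{sec:end}

We first make arbitrary solutions rigid by imposing congruences.

\begin{proof}[Proof of Proposition \ref{prop:count}]
Write $X_1,\ldots,X_s$ for the variables. Adjoin variables $X_i'$ and equations $X_i'=T^{e-e_i}X_i$, and let all variables range over $P_e$. This changes neither the solutions nor their tangent spaces. After doubling $\kappa$, we may thus assume that $B=P_e^s$. We may also assume that $\ep\le1$ and that $e$ is large.

Put $\sigma=\ep/(4\kappa)$, $b=\lceil\sigma e\rceil$ and $r=\lceil1/\sigma\rceil+2$. Fix distinct monic irreducible polynomials $\pi_1,\ldots,\pi_r$ of degree $b$. Let $a$ be one of the solutions to be counted. For a set $I$ of pairs $(i,j)$ with $1\le i\le s$ and $1\le j\le r$, put
\[\mathcal T_I=\{x\in P_{e+2b}^s:G'(a)x=0,\text{ and }\pi_j\mid x_i\text{ for all }(i,j)\in I\}.\]
Then $\dim\mathcal T_\emptyset\le m+2sb$.

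Suppose that $\mathcal T_I$ contains a non-zero $x$ of degree at most $e+b$. As $rb>e+b$, some coordinate $x_i$ is not divisible by some $\pi_j$. The subspace $P_{b-1}x\subset\mathcal T_I$ maps onto $\F_q[T]/(\pi_j)$ under reduction of the $i$th coordinate. So adding $(i,j)$ to $I$ lowers $\dim\mathcal T_I$ by $b$. Starting from the empty set, we reach a set $I$ such that $|I|b\le m+2sb$ and $\mathcal T_I$ has no non-zero element of degree at most $e+b$.

Group the solutions according to $I$ and the remainders $c_{ij}$ of $a_i$ modulo $\pi_j$ for $(i,j)\in I$. There are at most $2^{sr}q^{m+2sb}\ll q^{m+\ep e/2}$ groups. The members of one group extend to solutions, with all coordinates in $P_e$, of
\[G(X)=0,\qquad X_i=c_{ij}+\pi_jX_{ij}\quad((i,j)\in I).\]
This system has type $(\kappa',e)$, where $\kappa'$ depends only on $\kappa$ and $\ep$. By the choice of $I$, the extended solutions are $\sigma$-rigid. Proposition \ref{prop:rigid} bounds the size of each group by $O(q^{\ep e/2})$.
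\end{proof}

This also completes the proof of Theorem \ref{thm:mean}. Let $\mathfrak m$ be the set of minor arcs. Combining that theorem with Lemma \ref{lem:weyl}, we get for each fixed $j>2d$
\begin{equation}\label{eq:minor}
\E_\alpha 1_{\mathfrak m}(\alpha)|S(\alpha)|^j\le M(e)\max_{\alpha\in\mathfrak m}|S(\alpha)|^{j-2d}\ll q^{(j-d)e-(j-2d)2^{1-d}e+\ep e}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By \eqref{eq:minor} with $j=n$, the minor arcs contribute $O(q^{(n-d)e-\theta e})$. By Lemma \ref{lem:major}, the major arcs give the main term with an error of at most the same size, since $1/d\ge2^{1-d}$. The same lemma gives $\fS(f)\asymp1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:almost}]
Let $\mathcal E(f)$ be the contribution of the minor arcs to $N_{e,n}(f)$. By Parseval's identity and \eqref{eq:minor} with $j=2n$,
\[\sum_{f\in P_{de}}|\mathcal E(f)|^2\ll q^{(2n-d)e-3\theta e}\]
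for some $0<\theta<1/(2d)$. So $|\mathcal E(f)|\le q^{(n-d)e-\theta e}$ for all but $O(q^{de-\theta e})$ values of $f$. The second part of Lemma \ref{lem:major} handles the major arcs and bounds $\fS(f)$ from below.
\end{proof}

\end{document}
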